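\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{questionA}{Question A}
\newtheorem*{questionB}{Question B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cat}{{}^\frown}

\title{A Banach space with the Daugavet property and very few operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

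\begin{abstract}
We construct a separable real Banach space with the Daugavet property on which every operator is a scalar multiple of the identity plus a compact operator. Koszmider, Mart\'in, and Mer\'i (2009) left the existence of such a space open, even without separability and with strictly singular operators in place of compact ones. The construction also embeds every separable real Banach space isometrically into a separable extremely non-complex space, that is, one in which $\|\Id+T^2\|=1+\|T^2\|$ for all operators $T$. Finally, we show that the least possible numerical index of an extremely non-complex space is $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces below are real, and operators are bounded and linear.
An operator $T$ on $X$ satisfies the \emph{Daugavet equation} if
\[
  \|\Id+T\|=1+\|T\|,
\]
and $X$ has the \emph{Daugavet property} when all rank-one operators
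do. Daugavet~\cite{Daugavet1963} discovered that compact operators on
$C[0,1]$ obey this equation. By the work of Kadets, Shvidkoy,
Sirotkin, and Werner~\cite{KSSW2000}, a space with the Daugavet
property contains $\ell_1$, and all its weakly compact operators
satisfy the equation. The monograph~\cite{KMRZW} presents the theory
in detail.

The Daugavet equation always fails for $-\Id$, but it may hold for
all squares. A space is \emph{extremely non-complex} if
\[
  \|\Id+T^2\|=1+\|T^2\|
\]
for every operator $T$ on it. Godefroy asked whether there is such a
space of dimension greater than one; see~\cite[Question~4.11]{KMM2007}
and~\cite{KMM2009}. Koszmider, Mart\'in, and
Mer\'i~\cite{KMM2009,KMM2011} found examples by using the $C(K)$
spaces with few operators of Koszmider~\cite{Koszmider2004} and
Plebanek~\cite{Plebanek2004}. Recently, Langemets~\cite{Langemets2026}
proved that in dimension greater than one the identity for squares
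forces the Daugavet property, even if it is assumed only for
rank-one operators.

In the opposite direction, it is observed in~\cite{KMM2009} that a
space with the Daugavet property is extremely non-complex if each of
its operators is a scalar multiple of the identity plus a strictly
singular operator. The authors report that they could not find such
a space, which leaves the following problem.

\begin{questionA}[{see \cite[Section~1]{KMM2009}}]
Is there a Banach space with the Daugavet property on which every
operator is a strictly singular, or even compact, perturbation of a
scalar multiple of the identity?
\end{questionA}

The spaces of Gowers and Maurey~\cite{GM1993} and of Argyros and
Haydon~\cite{AH2011} have these two operator properties, respectively.
They do not contain $\ell_1$, so no equivalent norm gives them the
Daugavet property. The final section of~\cite{AH2011} announces an
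example with the scalar-plus-compact property, obtained with
Raikoftsalis, that does contain $\ell_1$. The Daugavet property asks
for much more, since it excludes, for instance, the Radon--Nikod\'ym
property. The spaces of Koszmider and Plebanek do not answer
Question~A either, because they carry all multiplication operators.

The extremely non-complex spaces of~\cite{KMM2009,KMM2011} are
nonseparable, and we know of no separable infinite-dimensional example
in the literature. This suggests a second problem.

\begin{questionB}
Is there a separable infinite-dimensional extremely non-complex space?
If so, which Banach spaces embed into one?
\end{questionB}

A single construction settles the two problems.

\begin{theorem*}
Let $Z$ be a separable Banach space, possibly $\{0\}$. There is a
separable $\mathcal L_\infty$-space $X$, containing $Z$ isometrically
as a subspace of infinite codimension, with the following properties,
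where $Q\colon X\to X/Z$ is the quotient map:
\begin{itemize}
\item[(i)] every operator on $X$ equals $\lambda\Id+S$ for some
$\lambda\in\R$ and some $S$ with $QS$ compact;
\item[(ii)] $\|\lambda\Id+S\|=|\lambda|+\|S\|$ whenever $\lambda\in\R$
and $QS$ is compact.
\end{itemize}
In particular, $X$ has the Daugavet property and is extremely
non-complex. If $Z=\{0\}$, then every operator on $X$ is a scalar
multiple of the identity plus a compact operator.
\end{theorem*}

We obtain $X$ from $Z$ by finite-dimensional extensions of three
kinds. The first kind yields the Daugavet property. This inductive
approach was used by Kadets and Werner~\cite{KW2004}, following
Bourgain and Rosenthal~\cite{BR1980}, and our extension is a variant
of those of Hamad~\cite{Hamad2026} and of Huang and Xu~\cite{HX2026}.
The second kind is due to Bourgain and Pisier~\cite{BP1983} and serves
only to make $X$ an $\mathcal L_\infty$-space. The third kind
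represents arbitrary vectors as images of Rademacher functions, up to
error terms. We arrange the error terms in a tree and impose upper
estimates along its branches, with a coding in the spirit of Maurey
and Rosenthal~\cite{MR1977} and of~\cite{GM1993}. The coding makes
every operator almost scalar on the error terms at some node, and a
Riesz product transfers this information to the whole space. Both
steps rest on a lower estimate for martingales in $X$. It is a form of
asymptotic midpoint convexity, which Baudier~\cite{Baudier2026} showed
to be compatible with the Daugavet property.

Assertions (i) and (ii) are Theorem~\ref{thm:operators} and
Proposition~\ref{prop:daugavet}, and the $\mathcal L_\infty$ structure
is Proposition~\ref{prop:linfty}. Section~\ref{sec:index} shows that
our spaces have numerical index one, whereas the optimal lower bound
for general extremely non-complex spaces is $1/2$.

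\section{Main results}

The closed unit ball of a normed space $X$ is denoted by $B_X$, and
$fJ$ is the composition of a functional $f$ with a linear map $J$.
For $\kappa\ge0$, let $C_\kappa=\ell_\infty^{2^\kappa}$ be the space of
functions on $\{-1,1\}^\kappa$ with the supremum norm. We regard
$C_{\kappa-1}$ as the subspace of $C_\kappa$ of functions that do not
depend on the last coordinate, and we write $r_\kappa$ for the last
coordinate function. On $E_\kappa=C_{\kappa-1}+\R r_\kappa$ we have
\begin{equation}\label{eq:l1sum}
  \|h+ar_\kappa\|=\|h\|+|a|\qquad(h\in C_{\kappa-1},\ a\in\R).
\end{equation}
Define integers by $q_1=4$, $N_j=(j!)^{q_j}$, and $q_{j+1}=q_j+N_j$.
Then
\begin{equation}\label{eq:scales}
  q_j\ge4,\qquad N_j^{1/q_j}=j!,\qquad N_j^{1/q_l}\le2\quad(l>j).
\end{equation}

\subsection{The construction}

Fix a separable Banach space $Z$ and a countable dense
$\mathbb Q$-linear subspace $Z_0$ of $Z$. A vector of the algebraic
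sum $Z\oplus c_{00}$ is \emph{rational} if its component in $Z$
belongs to $Z_0$ and its other coordinates are rational.

A \emph{string} is a tuple $s=(d;w_1,\dots,w_m)$, where $d\in\N$,
$m\ge0$, and the \emph{terms} $w_i$ are rational vectors. We put
$d(s)=d$. We write $s\cat w$ for $s$ with the term $w$ appended, and
$s\preceq u$ if $u$ arises from $s$ by appending finitely many terms,
possibly none. There are countably many strings, so we can fix an
injection $\sigma$ from the strings into $\N$ with $\sigma(s)\ge d(s)$.

We build normed spaces $Z=X_0\subset X_1\subset\cdots$ in stages. The
space $X_n$ is spanned by $Z$ and finitely many initial unit vectors
of $c_{00}$. Stage $n$ provides a linear map $J_n$ from some
$\ell_\infty^m$ into $Z\oplus c_{00}$, and $X_n$ is the sum of
$X_{n-1}$ and the range of $J_n$. We call $J_n$ \emph{free} if it maps
the unit vectors $e_1,\dots,e_m$ to the first $m$ unit vectors of
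$c_{00}$ outside $X_{n-1}$. Along the way, certain strings become
\emph{nodes}, as specified in Definition~\ref{def:nodes}. At the
outset, the nodes are the strings without terms, and $J_0=0$.

Each stage is assigned a \emph{task} of one of the following kinds.
There are countably many tasks, and we assign each of them to
infinitely many stages. If the task of stage $n$ is not admissible,
we put $X_n=X_{n-1}$ and $J_n=0$. Otherwise we perform it and call $n$
a D-stage, an L-stage, or an R-stage, according to its kind.

\begin{itemize}
\item[(D)] The task is $(y,m)$, with $y$ rational and $m\in\N$. It is
admissible if $y\in B_{X_{n-1}}$. We let $J_n$ be free on
$\ell_\infty^m$ and put
\[
  y_{n,l}=y+2J_ne_l\qquad(1\le l\le m).
\]
\item[(L)] The task is a linear map $U\colon F\to Z\oplus c_{00}$,
where $F\subset\ell_\infty^m$ has a basis in $\mathbb Q^m$ that $U$
maps to rational vectors. It is admissible if $U(F)\subset X_{n-1}$
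and $\|U\|\le\frac12$. We let $J_n$ be an extension of $U$ to
$\ell_\infty^m$ that maps a basis of a complement of $F$ to the first
unit vectors of $c_{00}$ outside $X_{n-1}$.
\item[(R)] The task is $(s,p,x)$, with $s$ a string, $p\ge0$ an
integer, and $x$ rational. It is admissible if $s$ is already a node,
$x\in B_{X_{n-1}}$, and either $p=0$ or $p$ is an earlier R-stage at
$s$ of level less than $d(s)$. We then say that $n$ is an R-stage
\emph{at $s$}. Its \emph{level} $\kappa$ is $1$ if $p=0$, and is one
more than the level of $p$ otherwise. We let $J_n$ be free on
$C_\kappa$ and define $R_n\colon E_\kappa\to X_n$ by
\[
  R_n(h+ar_\kappa)=J_n(h+ar_\kappa)-J_ph-\tfrac a3x
  \qquad(h\in C_{\kappa-1},\ a\in\R).
\]
\end{itemize}

\begin{definition}\label{def:nodes}
For a string $s$, let $A_s$ consist of the nonzero finite sums
\begin{equation}\label{eq:special}
  w=\sum_mR_mc_m,\qquad\sum_m\|c_m\|\le1,
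\end{equation}
where $m$ runs over R-stages at $s$ and the functions $c_m$ take
rational values. These vectors are called \emph{special}. A string
$(d;w_1,\dots,w_m)$ is a \emph{node} if
$w_i\in A_{(d;w_1,\dots,w_{i-1})}$ for every $i$. If $s\preceq u$ are
nodes, any subsequence of length at most $N_{\sigma(s)}$ of the terms
of $u$ that come after $s$ is called an \emph{$s$-chain}.
\end{definition}

Special vectors are rational. Since $R_mc\notin X_{m-1}$ for $c\ne0$,
a special vector $w$ determines its representation~\eqref{eq:special}
and the node $s$ with $w\in A_s$. Let $b(w)$ be the least $n$ with
$w\in X_n$, which is the largest $m$ with $c_m\ne0$. For a node $s$,
let $b(s)$ be the value of $b$ at its last term, or $0$ if it has no
terms. The nodes with $b(s)\le n$ depend only on the first $n$ stages,
so the recursion is well defined, and ``already a node'' in (R) means
a node with $b(s)<n$. In particular, the sum~\eqref{eq:special}
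involves only indices in the interval $(b(s),b(w)]$, and $b$ increases
strictly along the terms of a node.

We equip $X_n$ with the Minkowski functional of the absolutely convex
hull of the following vectors: those of $B_{X_{n-1}}$ and
$J_n(B_{\ell_\infty^m})$, the vectors $y_{n,l}$ if $n$ is a D-stage,
and all sums $\sum_ia_iw_i$, where $(w_i)$ is an $s$-chain in $X_n$
for some node $s$ and $(a_i)$ lies in the unit ball of
$\ell_{q_{\sigma(s)}}^*$. Thus a linear functional $f$ on $X_n$ has
norm at most one exactly when
\begin{itemize}
\item[(N1)] $f|_{X_{n-1}}\in B_{X_{n-1}^*}$ and $\|fJ_n\|\le1$;
\item[(N2)] $|f(y_{n,l})|\le1$ for all $l$, if $n$ is a D-stage;
\item[(N3)] $\sum_i|f(w_i)|^{q_{\sigma(s)}}\le1$ for every node $s$ and
every $s$-chain $(w_i)$ in $X_n$.
\end{itemize}
New special vectors appear only at R-stages, so at all other stages
(N3) follows from (N1).

We shall extend functionals over an R-stage $n$, with task $(s,p,x)$
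and level $\kappa$, by the following rule. Let $f\in X_{n-1}^*$ and
$\nu\in C_{\kappa-1}^*$. As $J_n$ is free, we can prescribe $fJ_n$ to
be a Hahn--Banach extension of the functional
$h+ar_\kappa\mapsto\nu(h)+\frac a3f(x)$ on $E_\kappa$.
By~\eqref{eq:l1sum}, the resulting extension of $f$ satisfies
\begin{equation}\tag{$\bigstar$}\label{eq:rule}
  \|fJ_n\|=\max\{\|\nu\|,\tfrac13|f(x)|\}
  \qquad\text{and}\qquad
  \|fR_n\|=\|\nu-fJ_p\|.
\end{equation}

\begin{lemma}\label{lem:basic}
The Minkowski functional above is a norm on $X_n$ that extends the
norm of $X_{n-1}$. Moreover:
\begin{itemize}
\item[(a)] at a D-stage, $\|x+y_{n,l}\|=\|x\|+1$ for all $x\in X_{n-1}$
and all $l$;
\item[(b)] at an L-stage, if $\|Uc\|\ge\frac13\|c\|$ on $F$, then
$\|J_nc\|\ge\frac13\|c\|$ on $\ell_\infty^m$;
\item[(c)] at an R-stage, $\|R_n\|\le1$ and
$\dist(R_n\mathbf1,X_{n-1})=1$.
\end{itemize}
\end{lemma}

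\begin{proof}
We first extend an arbitrary $f\in B_{X_{n-1}^*}$ so that (N1)--(N3)
hold.

At a D-stage, fix $l$ and prescribe $fJ_n=\frac12(1-f(y))e_l^*$. Then
$\|fJ_n\|\le1$, $f(y_{n,l})=1$, and $f(y_{n,l'})=f(y)$ for $l'\ne l$.
Starting from an $f$ that norms $x$, we also get (a).

At an L-stage, any extension of $fU$ of norm at most one can serve as
$fJ_n$. Under the hypothesis of (b), each $\mu\in(\ell_\infty^m)^*$ of
norm at most $\frac13$ extends $fU$ for some $f\in B_{X_{n-1}^*}$, by
the Hahn--Banach theorem. This gives (b).

At an R-stage, use~\eqref{eq:rule} with $\nu=fJ_p$, so that
$\|fJ_n\|\le1$ and $fR_n=0$. Only the last term $w$ of a chain in
$X_n$ can lie outside $X_{n-1}$. Removing the summand $R_nc_n$ from $w$
does not change $f(w)$, and leaves either zero or a special vector at
the same node. Hence (N3) reduces to the same condition for chains in
$X_{n-1}$.

It follows that the norm of $X_{n-1}$ is preserved. Next, let $f$
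vanish on $X_{n-1}$. Then $f$ satisfies (N1)--(N3) as soon as
$\|fJ_n\|\le\frac12$. At an R-stage, $\|fJ_n\|\le1$ suffices: $f$
vanishes on all terms of a chain except possibly the last, where its
value is $f(J_nc_n)$. These functionals show that we have a norm, and
that $\dist(R_n\mathbf1,X_{n-1})\ge1$. Finally, a special vector is a
chain of length one and so has norm at most one. By density,
$\|R_n\|\le1$.
\end{proof}

From now on, $X$ is the completion of $\bigcup_nX_n=Z\oplus c_{00}$.
The rational vectors are dense in $X$, and the subspaces $X_n$ are
closed. A task that is admissible once remains admissible, so it is
performed infinitely often. In particular, there are infinitely many
R-stages at each node $s$, and $\sigma$ is unbounded on the nodes
$u\succeq s$.

\begin{proposition}\label{prop:linfty}
The space $X$ is a separable $\mathcal L_\infty$-space, and hence has
a Schauder basis.
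\end{proposition}

\begin{proof}
Let $G\subset X$ have a finite basis of rational vectors. Using
finitely many functionals with rational values on this basis, we find
$I\colon G\to\ell_\infty^m$ with $2\|x\|\le\|Ix\|\le3\|x\|$. The map
$I^{-1}$ on $I(G)$ is the task of some L-stage. By
Lemma~\ref{lem:basic}(b), $G$ lies in a subspace of $X$ that is
$3$-isomorphic to $\ell_\infty^m$. Every finite-dimensional subspace of
$X$ is carried onto such a $G$ by an automorphism of $X$ arbitrarily
close to the identity, so $X$ is an $\mathcal L_\infty$-space.
Separable $\mathcal L_\infty$-spaces have bases by~\cite{JRZ1971}.
\end{proof}

\subsection{The Daugavet equation}

For $x\in X$ and an operator $S$ on $X$, put
\[
  |x|_k=\dist(x,X_k)
  \qquad\text{and}\qquad
  \beta(S)=\inf_k\,\sup_{x\in B_X}|Sx|_k.
\]
The seminorms $|\cdot|_k$ decrease pointwise to zero, and $\beta$ is a
seminorm dominated by the operator norm. The spaces $X_k/Z$ are
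finite-dimensional, and their union is dense in $X/Z$. Therefore
$\beta(S)=0$ if and only if $QS$ is compact.

\begin{proposition}\label{prop:daugavet}
If $QS$ is compact, then $\|\lambda\Id+S\|=|\lambda|+\|S\|$ for all
$\lambda\in\R$. In particular, $X$ has the Daugavet property.
\end{proposition}

\begin{proof}
By homogeneity, we may take $\lambda=1$. Given $\varepsilon>0$, choose
$k$ with $|Sx|_k<\varepsilon$ for all $x\in B_X$, a rational $y\in B_X$
with $\|Sy\|>\|S\|-\varepsilon$, and $m$ with $2\|S\|/m<\varepsilon$.
Let $n>k$ be a D-stage with task $(y,m)$. The average of the vectors
$y_{n,l}$ is within $2/m$ of $y$, so
$\|Sy_{n,l}\|>\|S\|-2\varepsilon$ for some $l$. Pick $x\in X_k$ with
$\|Sy_{n,l}-x\|<\varepsilon$. By Lemma~\ref{lem:basic}(a),
\[
  \|\Id+S\|\ge\|y_{n,l}+x\|-\varepsilon
  =1+\|x\|-\varepsilon>1+\|S\|-4\varepsilon.\qedhere
\]
\end{proof}

\subsection{Two constructions of functionals}

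Our first construction restricts a functional to the part of the tree
above a node. For a node $s$, let $Y_s$ be the linear span of
$\bigcup_{u\succeq s}A_u$.

\begin{lemma}\label{lem:restrict}
Let $s$ be a node, and let $g\in B_{X^*}$ vanish on $X_k$. There is
$g'\in X^*$ with $\|g'\|\le2$ that agrees with $g$ on $Y_s+X_k$ and
vanishes on $A_u$ for every node $u\not\succeq s$.
\end{lemma}

\begin{proof}
Put $\chi_u=1$ if $u\succeq s$, and $\chi_u=0$ otherwise. Starting with
$g'=0$ on $X_k$, we extend $g'$ one stage at a time so that
$\|g'\|\le2$ and
\begin{equation}\label{eq:restrict}
  \|(g'-\chi_ug)J_n\|\le1,\qquad(g'-\chi_ug)R_n=0
\end{equation}
whenever $n$ is an R-stage at $u$. This is trivial for $n\le k$. At
stages other than R-stages, take any norm-preserving extension.

At an R-stage $n$ with task $(u,p,x)$, the functional $f=g'-\chi_ug$ on
$X_{n-1}$ satisfies $\|f\|\le3$ and $\|fJ_p\|\le1$. Extend it
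by~\eqref{eq:rule} with $\nu=fJ_p$, and put $g'=f+\chi_ug$ on $X_n$.
Then~\eqref{eq:restrict} holds and $\|g'J_n\|\le2$. Also
$g'(w)\in\{0,g(w)\}$ for every special $w\in X_n$. Hence $g'/2$
satisfies (N1) and (N3). The continuous extension of $g'$ to $X$ has
the required properties by~\eqref{eq:restrict}.
\end{proof}

The second construction gives the lower estimate for martingales.
Suppose that we are given
\begin{equation}\label{eq:data}
  0\le k_0<k_1<\dots<k_N,\qquad
  g_i\in B_{X^*},\quad g_i|_{X_{k_{i-1}}}=0\quad(1\le i\le N).
\end{equation}
Write $I_i=(k_{i-1},k_i]$. For a special vector $w=\sum_mR_mc_m$ in
$A_u$, put
\[
  w^{(i)}=\sum_{m\in I_i}R_mc_m\in A_u\cup\{0\}.
\]
We say that $g_i$ \emph{detects} $w$ if $g_i(w^{(i)})\ne0$. The
data~\eqref{eq:data} are \emph{$s$-separated}, for a node $s$, if
$N=N_{\sigma(s)}$ and, for each $s$-chain, there is at most one $i$
such that $g_i$ detects a term of the chain. The symbol $\E$ denotes
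the average over $\theta\in\{-1,1\}^N$.

\begin{proposition}\label{prop:lower}
Given the data~\eqref{eq:data}, assume that either
\begin{itemize}
\item[(a)] $t=\frac16N^{-1/4}$, or
\item[(b)] the data are $s$-separated and $t=\frac1{6(j-1)!}$, where
$j=\sigma(s)$.
\end{itemize}
If $v_i\in X_{k_i}$ depends only on $\theta_1,\dots,\theta_{i-1}$ for
each $i$, then
\[
  \E\Bigl|\sum_{i=1}^N\theta_iv_i\Bigr|_{k_0}
  \ge t\sum_{i=1}^N\E\,g_i(v_i).
\]
\end{proposition}

\begin{proof}
We construct functionals $f_\theta$ on $X_{k_N}$ that have norm at most
one, vanish on $X_{k_0}$, and satisfy
\begin{equation}\label{eq:form}
  f_\theta=\phi_i+t\theta_ig_i\quad\text{on }X_{k_i},
\end{equation}
where $\phi_i$ depends only on $\theta_1,\dots,\theta_{i-1}$. This
suffices, because then $\E f_\theta(\theta_iv_i)=t\,\E\,g_i(v_i)$.

We proceed one stage at a time, for all $\theta$ simultaneously. On
$X_{k_{i-1}}$, the functional $f_\theta$ depends only on
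$\theta_1,\dots,\theta_{i-1}$ and $g_i$ vanishes, so we put
$\phi_i=f_\theta$ there. For $n\in I_i$, we extend $\phi_i$ from
$X_{n-1}$ to $X_n$ and define $f_\theta$ on $X_n$ by~\eqref{eq:form}.
Besides $\|f_\theta\|\le1$, we maintain the following conditions for
each R-stage $n\in I_i$, of level $\kappa$ at a node $u$:
\begin{gather}
  \|\phi_iJ_n\|\le\min\{1-t,\ \tfrac13+(\kappa-1)t\},\qquad
  \|\phi_iR_n\|\le t,\label{eq:inv1}\\
  \phi_iR_n=0\quad\text{if}\quad b(u)\ge k_{i-1}
  \quad\text{or}\quad d(u)t\le\tfrac23.\label{eq:inv2}
\end{gather}
Let $n\in I_i$ and put $\gamma=tg_i$. By induction,
$\|\phi_i\pm\gamma\|\le1$ on $X_{n-1}$, and hence $\|\phi_i\|\le1$
there. Note that $t\le\frac16$.

\emph{Extension over a D-stage.} We have
$|\phi_i(y)|+|\gamma(y)|\le1$. Let $\phi_i(y_{n,l})$ be the number
nearest to $\phi_i(y)$ among those of modulus at most
$1-|\gamma(y_{n,l})|$. Then $f_\theta$ satisfies (N2), and
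\[
  |\phi_i(y_{n,l}-y)|
  \le\max\{0,\ |\gamma(y_{n,l})|-|\gamma(y)|\}
  \le|\gamma(y_{n,l}-y)|.
\]
Summing over $l$ gives $\|\phi_iJ_n\|\le\|\gamma J_n\|\le t$. Thus
$\|f_\theta J_n\|\le2t$, and (N1) holds.

\emph{Extension over an L-stage.} Let $\phi_iJ_n$ be a norm-preserving
extension of $\phi_iU$. Then $\|f_\theta J_n\|\le\frac12+t$, and (N1)
holds.

\emph{Extension over an R-stage.} Let the task be $(u,p,x)$ and the
level $\kappa$. The functional $\mu=\phi_iJ_p$ is the average of
$f_\theta J_p$ over $\theta_i$. It is zero if $p\le k_0$. Otherwise
\eqref{eq:form} and~\eqref{eq:inv1} apply to stage $p$, of level
$\kappa-1$. In both cases,
\[
  \|\mu\|\le\min\{1,\ \tfrac13+(\kappa-1)t\}.
\]
Put $\nu=\mu$ if $\|\mu\|\le1-t$, and $\nu=(1-t)\mu$ otherwise. Extend
$\phi_i$ by~\eqref{eq:rule}. This gives~\eqref{eq:inv1}, and hence (N1)
for $f_\theta$. If $b(u)\ge k_{i-1}$, then $p=0$ or $p\in I_i$, so
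$\|\mu\|\le1-t$ by~\eqref{eq:inv1}. If $d(u)t\le\frac23$, then
$\|\mu\|\le\frac13+(d(u)-1)t\le1-t$. In either case $\nu=\mu$, which
proves~\eqref{eq:inv2}.

\emph{Verification of} (N3) \emph{at an R-stage.} By~\eqref{eq:inv1},
$\|f_\theta R_m\|\le2t$ for all R-stages $m\le n$. Hence
$|f_\theta(w)|\le2t$ for every special $w\in X_n$. Let $s'$ be any
node, let $(w_a)$ be an $s'$-chain in $X_n$ with $w_a\in A_{u_a}$, and
put $l=\sigma(s')$ and $q=q_l$.

The intervals $(b(u_a),b(w_a)]$ are pairwise disjoint. So there are at
most $N$ indices $a$ such that $b(u_a)<k_i<b(w_a)$ for some
$0\le i<N$. For every other $a$, either $w_a\in X_{k_0}$, and then
$f_\theta(w_a)=0$, or $(b(u_a),b(w_a)]$ lies in a single $I_i$, and
then $f_\theta(w_a)=t\theta_ig_i(w_a)$ by~\eqref{eq:inv2}. Since each
$g_i$ satisfies (N3),
\[
  \sum_a|f_\theta(w_a)|^q\le N(2t)^q+Nt^q\le N(3t)^q.
\]
The same sum is at most $N_l(2t)^q$, since the chain has at most $N_l$
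terms. Therefore
\begin{equation}\label{eq:chain}
  \Bigl(\sum_a|f_\theta(w_a)|^q\Bigr)^{1/q}
  \le3t\min\{N,N_l\}^{1/q_l}.
\end{equation}
In case (a), the right side is at most $3tN^{1/4}<1$. In case (b),
by~\eqref{eq:scales}, it is at most $3t\,l!<1$ if $l<j$, and at most
$6t\le1$ if $l>j$.

There remains case (b) with $l=j$. Then $s'=s$, because $\sigma$ is
injective. We have $d(u_a)=d(s)\le j\le2(j-1)!$, so
$d(u_a)t\le\frac13$, and~\eqref{eq:inv2} yields
\[
  f_\theta(w_a)=t\sum_{i=1}^N\theta_ig_i(w_a^{(i)}).
\]
As the data are $s$-separated, only one index $i$ contributes, and it
is the same for all $a$. For this $i$, we have $w_a^{(i)}\in\{0,w_a\}$
for all but at most two $a$. Thus
$\sum_a|f_\theta(w_a)|^q\le3t^q<1$. This proves (N3) and completes the
induction.
\end{proof}

\subsection{The operators}

In this subsection, $T$ is an operator on $X$ with $\|T\|\le1$. We
begin by comparing the lower estimate with the upper estimate for
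chains.

\begin{lemma}\label{lem:compare}
Let the data~\eqref{eq:data} be $s$-separated, let $j=\sigma(s)$, and
let $(w_1,\dots,w_N)$ be an $s$-chain. If $|Tw_i|_{k_i}<1/j!$ and
$g_i(Tw_i)\ge\delta$ for all $i$, then $\delta\le13/j$.
\end{lemma}

\begin{proof}
Choose $v_i\in X_{k_i}$ with $\|Tw_i-v_i\|<1/j!$. By the definition of
the norm and~\eqref{eq:scales},
$\|\sum_i\theta_iw_i\|\le N^{1-1/q_j}=N/j!$. Hence
$\|\sum_i\theta_iv_i\|\le2N/j!$, and Proposition~\ref{prop:lower}(b)
gives
\[
  \frac N{6(j-1)!}\Bigl(\delta-\frac1{j!}\Bigr)\le\frac{2N}{j!}.
\]
So $\delta\le12/j+1/j!\le13/j$.
\end{proof}

\begin{lemma}\label{lem:cone}
For every node $s$ and every $\varepsilon>0$, there are a node
$u\succeq s$ and an integer $k$ such that
$\dist(Tw,Y_s+X_k)\le\varepsilon$ for all $w\in A_u$.
\end{lemma}

\begin{proof}
Extending $s$ makes $Y_s$ smaller, so we may assume that
$j=\sigma(s)>13/\varepsilon$. Suppose that the conclusion fails, and
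put $k_0=0$. For $i=1,\dots,N_j$, choose successively
$w_i\in A_{s\cat w_1\cat\cdots\cat w_{i-1}}$, a functional
$g_i\in B_{X^*}$ that vanishes on $Y_s+X_{k_{i-1}}$ and satisfies
$g_i(Tw_i)>\varepsilon$, and $k_i>k_{i-1}$ with $|Tw_i|_{k_i}<1/j!$.
No $g_i$ detects a term of an $s$-chain, so these data are
$s$-separated. This contradicts Lemma~\ref{lem:compare}.
\end{proof}

\begin{lemma}\label{lem:line}
For every $d\in\N$ and every $\varepsilon>0$, there are a node $u$ with
$d(u)=d$ and an integer $k$ such that
$\dist(Tw,\R w+X_k)\le\varepsilon$ for all $w\in A_u$.
\end{lemma}

\begin{proof}
Suppose not. Fix a node $s$ with $d(s)=d$ and
$j=\sigma(s)>52/\varepsilon$. Put $N=N_j$, $k_0=0$, and $u_0^+=s$. For
$i=1,\dots,N$ we make the following choices.

Take an R-stage $m>k_{i-1}$ at $u_{i-1}^+$, and put
\[
  z_i=R_m\mathbf1,\qquad s_i=u_{i-1}^+\cat z_i.
\]
By Lemma~\ref{lem:cone}, there are $u_i\succeq s_i$ and $k\ge b(u_i)$
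such that
\begin{equation}\label{eq:near}
  \dist(Tw,Y_{s_i}+X_k)\le\varepsilon/6\qquad(w\in A_{u_i}).
\end{equation}
Note that $k>k_{i-1}$. By our supposition, there are $w_i\in A_{u_i}$
and $g\in B_{X^*}$ such that $g$ vanishes on $\R w_i+X_k$ and
$g(Tw_i)>\varepsilon$. Apply Lemma~\ref{lem:restrict} to $g$ and $s_i$,
and put $g_i=g'/2$. The functional $g'-g$ has norm at most $3$ and
vanishes on $Y_{s_i}+X_k$, so~\eqref{eq:near} gives
\[
  g_i(Tw_i)>\varepsilon/4.
\]
Put $u_i^+=u_i\cat w_i$. Then $g_i$ vanishes on $X_{k_{i-1}}$, on every
term of $u_i^+$, and on $A_u$ for every $u\not\succeq s_i$. Finally,
choose $k_i\ge b(w_i)$ with $|Tw_i|_{k_i}<1/j!$.

We claim that these data are $s$-separated. Observe first that if
$g_i$ detects $w\in A_u$, then $u\succeq s_i$ and $b(u)<k_i$. Assume
that $g_i$ detects a term $w\in A_u$ of an $s$-chain, and that some
$g_{i'}$ with $i'>i$ also detects a term of this chain. Let $\bar u$ be
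a node from whose terms the chain is taken. Both $u\cat w$ and
$s_{i+1}\preceq s_{i'}$ are initial segments of $\bar u$. Since
$b(u)<k_i<b(s_{i+1})$, we obtain
\[
  s_i\preceq u,\qquad u\cat w\preceq s_{i+1}=u_i^+\cat z_{i+1}.
\]
If $w=z_{i+1}$, then $w^{(i)}=0$. Otherwise $w$ is a term of $u_i^+$
and $(b(u),b(w)]\subset I_i$, so $g_i(w^{(i)})=g_i(w)=0$. In neither
case does $g_i$ detect $w$, which proves the claim.

As $(w_1,\dots,w_N)$ is an $s$-chain, Lemma~\ref{lem:compare} gives
$\varepsilon/4\le13/j$, contrary to the choice of $s$.
\end{proof}

\begin{lemma}\label{lem:scalar}
For every $d\in\N$, there are a node $u$ with $d(u)=d$, an integer $k$,
and $\lambda\in[-2,2]$ such that $|Tw-\lambda w|_k\le1/d$ for all
$w\in A_u$.
\end{lemma}

\begin{proof}
Take $u$ and $k$ from Lemma~\ref{lem:line}, with $\varepsilon=1/(12d)$.
For each R-stage $m>k$ at $u$, put $z_m=R_m\mathbf1\in A_u$ and choose
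$\lambda_m$ with $|Tz_m-\lambda_mz_m|_k\le\varepsilon$. By
Lemma~\ref{lem:basic}(c), $|z_m|_k=|z_m|_{m-1}=1$, so
$|\lambda_m|\le2$. Let $\lambda$ be a cluster point of $(\lambda_m)$.

Fix $w\in A_u$. Choose such a stage $m>b(w)$ with
$|Tw|_{m-1}\le\varepsilon$ and $|\lambda_m-\lambda|\le\varepsilon$.
Since $\frac12(w+z_m)\in A_u$, there is $\alpha\in\R$ with
$|(T-\alpha\Id)(w+z_m)|_k\le2\varepsilon$. Thus
\[
  |Tw-\alpha w+(\lambda_m-\alpha)z_m|_k\le3\varepsilon.
\]
Passing to the smaller seminorm $|\cdot|_{m-1}$, which vanishes at $w$,
we get $|\lambda_m-\alpha|\le4\varepsilon$. Consequently
$|Tw-\alpha w|_k\le7\varepsilon$ and $|\alpha-\lambda|\le5\varepsilon$,
so $|Tw-\lambda w|_k\le12\varepsilon$.
\end{proof}

We now pass from special vectors to the whole space. The bounded
complex Riesz products in the proof are a classical device of Salem
and Zygmund~\cite{SZ1947}.

\begin{theorem}\label{thm:operators}
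Every operator on $X$ has the form $\lambda\Id+S$ with $\lambda\in\R$
and $QS$ compact.
\end{theorem}

\begin{proof}
It is enough to treat $T$ with $\|T\|\le1$. Fix $d\in\N$, take $u$,
$k_0$, and $\lambda_d$ from Lemma~\ref{lem:scalar}, and put
$S=T-\lambda_d\Id$. We shall prove that
\begin{equation}\label{eq:goal}
  \beta(S)\le168\,d^{-1/4}.
\end{equation}
Any cluster point $\lambda$ of $(\lambda_d)$ then satisfies
$\beta(T-\lambda\Id)=0$, as required.

We have $\|S\|\le3$. By Lemma~\ref{lem:scalar} and density, for every
R-stage $n$ at $u$ and every $c$ in the domain of $R_n$,
\begin{equation}\label{eq:small}
  |SR_nc|_{k_0}\le\|c\|/d.
\end{equation}
For $\theta\in\{-1,1\}^d$ and $0\le i\le d$, define real functions
$a_i,h_i\in C_i$ by
\[
  a_i+\sqrt{-1}\,h_i
  =\prod_{l=1}^i\bigl(1+\sqrt{-1}\,d^{-1/2}\theta_lr_l\bigr).
\]
They depend only on $\theta_1,\dots,\theta_i$. We have $h_0=0$ and
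\begin{equation}\label{eq:riesz}
  \|h_i\|\le(1+1/d)^{d/2}<2,\qquad
  \E\,a_i=\mathbf1,\qquad
  h_i=h_{i-1}+d^{-1/2}\theta_ia_{i-1}r_i.
\end{equation}

Let $0<\delta<\beta(S)$ and put $n_0=0$. For $i=1,\dots,d$, we proceed
as follows. Choose a rational $x_i\in B_X$ with
$|Sx_i|_{k_{i-1}}>\delta$, and $g_i\in B_{X^*}$ that vanishes on
$X_{k_{i-1}}$ and satisfies $g_i(Sx_i)>\delta$. Since $i\le d(u)$,
there is an R-stage $n_i$, of level $i$, with task $(u,n_{i-1},x_i)$.
The vector
\[
  \xi_i=SJ_{n_i}(a_{i-1}r_i)
\]
depends only on $\theta_1,\dots,\theta_{i-1}$. Choose $k_i>k_{i-1}$ and
$v_i\in X_{k_i}$, depending on the same signs, with
$\|v_i-\xi_i\|\le1/d$.

By~\eqref{eq:riesz} and the definition of $R_{n_i}$,
\[
  J_{n_i}h_i-J_{n_{i-1}}h_{i-1}
  =R_{n_i}h_{i-1}+d^{-1/2}\theta_iJ_{n_i}(a_{i-1}r_i).
\]
Summing over $i$ and applying $S$, we obtain
\[
  d^{-1/2}\sum_{i=1}^d\theta_i\xi_i
  =SJ_{n_d}h_d-\sum_{i=1}^dSR_{n_i}h_{i-1}.
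\]
By~\eqref{eq:small} and~\eqref{eq:riesz}, the seminorm $|\cdot|_{k_0}$
of the right side is at most $6+2$. Hence
\[
  \Bigl|\sum_{i=1}^d\theta_iv_i\Bigr|_{k_0}\le8\sqrt d+1\le9\sqrt d
  \qquad\text{for all }\theta.
\]
On the other hand,
$\E\,\xi_i=SJ_{n_i}r_i=\frac13Sx_i+SR_{n_i}r_i$. Since $g_i$ vanishes
on $X_{k_0}$, it follows from~\eqref{eq:small} that
$\E\,g_i(v_i)\ge\delta/3-2/d$. Proposition~\ref{prop:lower}(a), with
$N=d$, now yields
\[
  \frac{d^{3/4}}6\Bigl(\frac\delta3-\frac2d\Bigr)\le9\sqrt d.
\]
Thus $\delta\le162\,d^{-1/4}+6/d$, and~\eqref{eq:goal} follows.
\end{proof}

Theorem~\ref{thm:operators} and Proposition~\ref{prop:daugavet} give
the answers to Questions~A and~B.

\begin{corollary}\label{cor:compact}
There is a Banach space with a Schauder basis and the Daugavet
property on which every operator is a scalar multiple of the identity
plus a compact operator. An operator $T$ on this space is compact if
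and only if both $T$ and $-T$ satisfy the Daugavet equation.
\end{corollary}

\begin{proof}
Take $Z=\{0\}$. If $T=\lambda\Id+S$ with $S$ compact, then
$\|\Id+T\|=|1+\lambda|+\|S\|$ and $\|T\|=|\lambda|+\|S\|$. So $T$
satisfies the Daugavet equation exactly when $\lambda\ge0$.
\end{proof}

\begin{corollary}\label{cor:universal}
Every separable Banach space embeds isometrically into a separable
extremely non-complex $\mathcal L_\infty$-space.
\end{corollary}

\begin{proof}
Let $T=\lambda\Id+S$ with $QS$ compact. Then $T^2=\lambda^2\Id+S'$,
where $S'=S(2\lambda\Id+S)$, and $QS'$ is compact. Therefore
$\|\Id+T^2\|=1+\lambda^2+\|S'\|=1+\|T^2\|$.
\end{proof}

\begin{remark}
For general $Z$, one cannot require $S$ itself to be compact in the
main theorem. Indeed, by Sobczyk's theorem, $Z=c_0$ is complemented in
every separable superspace. If $Z$ is reflexive, however, compactness
of $QS$ gives $S^{**}(X^{**})\subset X+Z^{\perp\perp}=X$, so $S$ is
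weakly compact.
\end{remark}

\section{Comparison with numerical index one}\label{sec:index}

The \emph{numerical range} and the \emph{numerical radius} of an
operator $T$ on a nonzero Banach space $X$ are
\[
  V(T)=\{f(Tx):x\in B_X,\ f\in B_{X^*},\ f(x)=1\},
  \qquad v(T)=\sup_{a\in V(T)}|a|.
\]
The \emph{numerical index} of $X$ is $n(X)=\inf\{v(T):\|T\|=1\}$. We
use the classical formula
\[
  \sup V(T)=\lim_{t\downarrow0}\frac{\|\Id+tT\|-1}t;
\]
see~\cite{BD1971}. If $T$ satisfies the Daugavet equation, then so does
$tT$ for $0<t<1$, and therefore $\sup V(T)=\|T\|$.

On the spaces of the main theorem, one of $T$ and $-T$ satisfies the
Daugavet equation for every $T$, so their numerical index is one.
Mart\'in and Mer\'i~\cite{MM2011} proved that every extremely
non-complex space has positive numerical index. We now find the best
lower bound. It shows in particular that, unlike the Daugavet
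property~\cite{Langemets2026}, numerical index one does not follow
from the identity for squares.

\begin{proposition}\label{prop:half}
Every nonzero extremely non-complex Banach space has numerical index
at least $1/2$.
\end{proposition}

\begin{proof}
Let $T$ be an operator and let $\lambda>v(T)$. For $\rho\ge\lambda$ and
every $x$,
\[
  \|\rho x\pm Tx\|\ge(\lambda-v(T))\|x\|.
\]
The operators $\rho\Id\pm T$ are invertible for large $\rho$, and so,
by the method of continuity, for all $\rho\ge\lambda$. Thus the spectra
of the complexifications of $\lambda\Id\pm T$ avoid $(-\infty,0]$.
Their principal square roots, given by the holomorphic functional
calculus, commute with complex conjugation. Hence $\lambda\Id\pm T$ are
squares of real operators, and they satisfy the Daugavet equation. It
follows that
\[
  \|\lambda\Id\pm T\|=\sup V(\lambda\Id\pm T)\le\lambda+v(T).
\]
The triangle inequality gives $\|T\|\le\lambda+v(T)$. Letting $\lambda$
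decrease to $v(T)$, we obtain $\|T\|\le2v(T)$.
\end{proof}

Plebanek~\cite{Plebanek2004} constructed a perfect compact Hausdorff
space $K$ such that every operator on $C(K)$ is $g\Id+S$, with
$g\in C(K)$ and $S$ weakly compact. The space $C(K)$ is extremely
non-complex by~\cite[Section~2]{KMM2009}. Renorming one of its
hyperplanes shows that Proposition~\ref{prop:half} is sharp.

\begin{example}
Fix $\omega_0\in K$, and equip $H=\{x\in C(K):x(\omega_0)=0\}$ with the
equivalent norm $\|x\|=\max x-\min x$. Then $H$ is extremely
non-complex and $n(H)=1/2$.
\end{example}

\begin{proof}
The hyperplane $H$ is complemented in $C(K)$ and invariant under
multiplications. So every operator on $H$ is a multiplication plus a
weakly compact operator, and its square has the form $U=g\Id+S$ with
$g\ge0$ and $S$ weakly compact. As $C(K)$ has the Dunford--Pettis
property, $S$ maps weakly null sequences to norm null sequences.

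Assume that $U\ne0$, let $0<\varepsilon<\|U\|$, and choose $x\in H$
with $\|x\|=1$ and $\|Ux\|>\|U\|-\varepsilon$. Since $K$ is perfect,
there are disjoint nonempty open sets
$O,O'\subset K\setminus\{\omega_0\}$ such that
\[
  Ux(\omega)-Ux(\omega')>\|U\|-\varepsilon
  \qquad(\omega\in O,\ \omega'\in O').
\]
There are also continuous functions $\varphi_n,\psi_n\colon K\to[0,1]$
with pairwise disjoint supports, contained in $O$ and $O'$
respectively, and points with
$\varphi_n(\omega_n)=\psi_n(\omega_n')=1$. Put
\[
  x_n=x+(\max x-x)\varphi_n-(x-\min x)\psi_n.
\]
Then $x_n\in B_H$, $x_n\to x$ weakly, $x_n(\omega_n)=\max x$, and
$x_n(\omega_n')=\min x$. Evaluating at $\omega_n$ and $\omega_n'$, and
using $g\ge0$, we find
\[
  \|x_n+Ux_n\|\ge1+Ux(\omega_n)-Ux(\omega_n')-\|S(x_n-x)\|.
\]
Hence $\|\Id+U\|\ge1+\|U\|-\varepsilon$, and $H$ is extremely
non-complex.

Next, choose distinct $\omega,\omega'\in K\setminus\{\omega_0\}$ and a
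continuous $h\colon K\to[0,1]$ with $h(\omega)=1$ and $h(\omega')=0$.
Since $\min x\le0\le\max x$ for $x\in H$, multiplication by $h$ or by
$1-h$ is a contraction on $H$. So $T=(2h-1)\Id$ satisfies
$\|\Id\pm T\|\le2$, which gives $v(T)\le1$. If $x\in H$ satisfies
$0\le x\le1$ and $x(\omega)=x(\omega')=1$, then $\|x\|=1$ and
$\|Tx\|=2$. Thus $n(H)\le1/2$, and equality follows from
Proposition~\ref{prop:half}.
\end{proof}

\section*{AI disclosure statement}
The proofs and the text of this paper were produced by an AI system.

\end{document}
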